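\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\parent}{\mathrm{par}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\BfPara}[1]{\smallskip\noindent{\bf #1.}}

\begin{document}
\title{On the Price of Strong Diameter in Graph Covers and Partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether a graph that decomposes well into clusters of small
weak diameter must also decompose well into clusters of small strong
diameter. We show that it need not, and determine the size of the loss.

Let an $n$-vertex graph have weak-diameter padded decompositions with
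parameter $\beta$, and let $8\le\beta\le k\le\log n$. We construct
strong-diameter sparse covers with overlap at most $n^{1/k}\log^2n$ and
stretch $2^{O(\sqrt{\log\beta\log k})}$. For $\beta=k^{o(1)}$ this
reduces the $O(k)$ stretch of Awerbuch and Peleg to $k^{o(1)}$. We
prove a matching lower bound. When $\beta\to\infty$ and
$\beta=k^{o(1)}$, the optimal stretch is
$2^{(1+o(1))\sqrt{2\log\beta\log k}}$.

For partitions that cut each edge with probability at most a small
constant times its length, where lengths are at least 1, the optimal
strong diameter is $2^{\Theta(\sqrt{\log\beta\log\log n})}$. The upper
bound uses a procedure that turns overlapping Steiner trees into
disjoint connected clusters with a loss independent of $n$. Finally, we
show that the cluster aggregation problem requires detour
$\Omega(\log n)$, which is tight, even in outerplanar graphs.
\end{abstract}

\section{Introduction}
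The {\em weak}\/ diameter of a cluster is measured in the whole graph,
and its {\em strong}\/ diameter is measured in the subgraph that it
induces. Weak diameter depends only on the shortest-path metric. Strong
diameter is needed when a cluster has to supply its own paths, as in
routing, synchronization, and the construction of spanning trees.

In this paper, we compare the two notions on an arbitrary graph. The
only assumption is that its metric is easy to decompose: for every
$\Delta$, some random partition of weak diameter $\Delta$ keeps each
ball of radius $\Delta/\beta$ in one cluster with probability at least
$1/2$. We ask what this implies about covers and partitions of small
strong diameter.

\BfPara{Motivation} Busch, Dutta, Radhakrishnan, Rajaraman and
Srinivasagopalan~\cite{BDRRS} asked whether the guarantees known for
universal Steiner trees and related problems in metrics survive when the
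solution must be a subgraph. They traced the difficulty to the
construction of strong-diameter partitions. Such constructions have
since caught up with the weak-diameter ones in several graph classes,
through arguments that use the structure of each class~\cite{F19}. This
raises two possibilities. There might be a general conversion from weak
to strong diameter that loses only a constant factor. Alternatively,
weak decompositions might in general give nothing beyond the $O(\log n)$
bound that holds in all graphs. We rule out both and find the rate in
between.

\subsection{Our results and techniques}
An $(\alpha,\tau,\gamma)$-cover is a family of clusters of strong
diameter at most $\alpha\gamma$ such that every ball of radius $\gamma$
lies in some cluster and every vertex lies in at most $\tau$ clusters.
We call $\alpha$ the {\em stretch}\/ and $\tau$ the {\em overlap}. A
graph satisfying the assumption above is {\em weakly $\beta$-padded}.

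\begin{itemize}
\item {\bf From weak partitions to strong covers:} For
$2\le\beta\le k$, every weakly $\beta$-padded graph has, for every
$\gamma$, a cover of stretch $2^{O(\sqrt{\log\beta\log k})}$ and
overlap $k^{o(1)}n^{1/k}\log n$. In particular, if
$\beta=\log^{o(1)}n$, then stretch $\log^{o(1)}n$ is possible with
overlap $\log^{1+o(1)}n$. (Section~\ref{sec:covers})
\end{itemize}

The algorithm labels every vertex by itself and then lets the labels
compete inside weak clusters of decreasing diameter. In every round a
label may travel the same long distance, but only within its current
weak cluster. Round $i$ roughly divides the logarithm of the number of
labels near a vertex by $\beta^i$. Thus $m$ rounds gain a factor of
about $\beta^{m^2/2}$ for a stretch of about $\beta^m$.

To obtain a partition, the overlap must be removed. We prove a general
result for this purpose, whose bound does not involve the size of the
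graph.

\begin{itemize}
\item {\bf From strong covers to strong partitions:} Suppose that edge
lengths are at least 1, and that the parts of a partition are spanned by
Steiner trees of depth $D$, with each vertex in at most $\tau$ trees.
Then some random partition of strong diameter
$\mathrm{poly}(D,\log\tau,1/\epsilon)$ cuts each edge $e$ inside a part
with probability at most $\epsilon w(e)$. As a consequence, for
$\beta\le\log n$, a weakly $\beta$-padded graph has a random partition
of strong diameter $\epsilon^{-4}2^{O(\sqrt{\log\beta\log\log n})}$
that cuts every edge $e$ with probability at most $\epsilon w(e)$.
(Section~\ref{sec:partitions})
\end{itemize}

Here each vertex is lent, with small probability, to one of the trees
passing through it. Vertices then try to get close to the root of their
tree using only the vertices available to that tree. If there were many
equally good places to get stuck, one of them would probably have been
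lent to the tree. So there are few such places, and neighbouring
vertices can agree on one.

Both bounds are optimal up to the constant in the exponent.

\begin{itemize}
\item {\bf Lower bounds:} For $8\le\beta\le k\le\log n$, there are
weakly $\beta$-padded graphs in which covers of overlap
$n^{1/k}\log^2n$ need stretch $2^{\Omega(\sqrt{\log\beta\log k})}$.
There are also graphs whose metric is within a factor 8 of an
ultrametric, but in which every random partition of strong diameter
$2^{o(\sqrt{\log\log n})}$ cuts some unit edge with probability
$1-o(1)$. In these graphs every random spanning tree has expected
stretch $2^{\Omega(\sqrt{\log\log n})}$. (Section~\ref{sec:lower})
\end{itemize}

In particular, no function of the weak padding parameter bounds the
strong one. Our last result concerns the cluster aggregation problem,
which was introduced in~\cite{BDRRS} to build hierarchies of strong
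partitions. That paper achieved a detour of $O(\log^2n)$ times the
cluster diameter and left an improvement open. The bound was reduced to
$O(\log n)$ in~\cite{BCFHHR}.

\begin{itemize}
\item {\bf Cluster aggregation:} The $O(\log n)$ bound is optimal, even
for outerplanar graphs with two portals. (Section~\ref{sec:agg})
\end{itemize}

These results are about the decompositions themselves. They do not
improve the worst-case stretch of universal Steiner trees.

\subsection{Related work}
Awerbuch and Peleg~\cite{AP} constructed covers of stretch $O(k)$ and
overlap $O(kn^{1/k})$ in every graph. Every graph also has a random
partition of strong diameter $O(\epsilon^{-1}\log n)$ that cuts each
edge $e$ with probability at most $\epsilon w(e)$~\cite{Bar,MPX}. To our
knowledge, nothing better was known under the sole assumption of weak
padding. Weak padded decompositions with parameters independent of $n$
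exist for minor-free graphs~\cite{KPR,AGGNT,CF} and doubling
metrics~\cite{GKL}. Strong decompositions for these classes were
obtained in~\cite{AGMW,AGGNT,F19}.

Weak clusters equipped with Steiner trees of low congestion arise in
distributed computing~\cite{RG}. Chang and Ghaffari~\cite{CG} convert
algorithms for such clusterings into strong-diameter algorithms. Their
conversion loses a factor logarithmic in $n$, so it gives no information
in the range considered here.

Filtser~\cite{F20} separated weak from strong diameter for {\em sparse
partitions}, in which every small ball must meet few clusters. His
examples are trees, which have strong covers and strong padded
decompositions with constant parameters. For expected stretch, the
logarithmic worst-case bound for tree metrics~\cite{FRT} is matched by
spanning trees in a recent preprint~\cite{Haj}. Our lower bound shows
that no such match holds graph by graph.

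Several of our tools are borrowed. Clustering by exponential shifts is
due to Miller, Peng and Xu~\cite{MPX}, and Filtser~\cite{F19,F20} used
it with few competing centers and to count the clusters meeting a ball.
Lemma~\ref{lem:pieces} is an edge version of the reduction from covers
to weak decompositions of Conroy and Filtser~\cite{CF}. The lower bound
gadget follows the pattern of Tutte's construction of graphs with large
chromatic number~\cite{Des}. The cluster aggregation instance resembles
the recursive outerplanar examples used for tree spanners~\cite{KLMPW}.

\section{Definitions and notations}
Let $G=(V,E,w)$ be an undirected graph with $n$ vertices and edge
lengths $w(e)\ge1$. A {\em unit edge}\/ has length 1. We write $d$ for
distance in $G$, $B(v,\rho)$ for the closed ball of radius $\rho$, and
$d_X$ for distance in the induced subgraph $G[X]$. Distances to empty or
unreachable sets are infinite. The weak and strong diameters of a
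cluster $C\subseteq V$ are $\max_{u,v\in C}d(u,v)$ and
$\max_{u,v\in C}d_C(u,v)$. The {\em depth}\/ of a rooted tree is the
largest length of a path from its root. A partition {\em cuts}\/ an edge
if it separates the endpoints. We write $\log$ for $\log_2$.

\begin{definition}[Weak padding]
For $\beta\ge2$, the graph $G$ is {\em weakly $\beta$-padded}\/ if for
every $\Delta>0$ there is a random partition of $V$ into clusters of
weak diameter at most $\Delta$ such that, for each $v$, the ball
$B(v,\Delta/\beta)$ lies in one cluster with probability at least $1/2$.
\end{definition}

We say that $G$ is {\em $\beta$-ultrametric}\/ if $u\le d\le\beta u$
for some ultrametric $u$ on $V$. Such a graph is weakly $\beta$-padded:
take the classes of the equivalence relation $u(x,y)\le\Delta/\beta$.

\begin{definition}[$(\alpha,\tau,\gamma)$-cover]
An $(\alpha,\tau,\gamma)$-cover is a family of clusters satisfying:
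\begin{enumerate}
\item {\bf Strong diameter:} Each cluster has strong diameter at most
$\alpha\gamma$.
\item {\bf Covering:} Each ball $B(v,\gamma)$ is contained in a cluster.
\item {\bf Overlap:} Each vertex belongs to at most $\tau$ clusters.
\end{enumerate}
\end{definition}

The next notion lets us prove lower bounds for covers and random
partitions together.

\begin{definition}[Packing]
A {\em $\Delta$-packing}\/ assigns weights $y_C\ge0$ to the clusters of
strong diameter at most $\Delta$, with $\sum_{C\ni v}y_C\le1$ for every
vertex $v$. Its {\em value}\/ is the minimum of
$\sum_{C\supseteq e}y_C$ over the unit edges $e$. We write
$\val_\Delta(G)$ for the largest value of a $\Delta$-packing.
\end{definition}

\BfPara{Shifted assignments} Given $X\subseteq V$, sets
$S_j\subseteq X$ and reals $b_j$, the {\em score}\/ of index $j$ at
$v\in X$ is $b_j-d_X(v,S_j)$. The {\em winner}\/ at $v$ is the index of
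largest score, with ties broken by a fixed order. In our uses the
largest score is always finite. We need two standard facts.

\begin{lemma}\label{lem:path}
If $j$ wins at $v$, then $j$ wins at every vertex of a shortest path
from $v$ to $S_j$ in $G[X]$.
\end{lemma}
\begin{proof}
Moving a distance $t$ along the path raises the score of $j$ by $t$, and
every other score by at most $t$.
\end{proof}

\begin{lemma}\label{lem:shift}
Let $a_1,\dots,a_N$ be reals, let $\xi_1,\dots,\xi_N$ be independent
exponential variables of rate $\theta$, and let $t\ge0$. Let $Z$ count
the indices $j$ with $a_j+\xi_j\ge\max_i(a_i+\xi_i)-t$. Then
$\E Z\le e^{\theta t}$ and $\Pr[Z\ge2]\le\theta t$.
\end{lemma}
\begin{proof}
Put $M_j=\max_{i\ne j}(a_i+\xi_i)-a_j$, so that
$\sum_j\Pr[\xi_j>M_j]=1$. Conditioning on $M_j$ gives
\[
\Pr[\xi_j\ge M_j-t]\le e^{\theta t}\Pr[\xi_j>M_j],\qquad
\Pr[\xi_j>M_j+t]\ge e^{-\theta t}\Pr[\xi_j>M_j].
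\]
Summing over $j$ gives $\E Z\le e^{\theta t}$ and
$\Pr[Z=1]\ge e^{-\theta t}\ge1-\theta t$.
\end{proof}

\section{From weak partitions to strong covers}\label{sec:covers}

\begin{theorem}\label{thm:cover}
Let $G$ be weakly $\beta$-padded, let $k\ge2$, and put
$m=\lceil\sqrt{2\log k/\log\beta}\,\rceil$. For every $\gamma>0$, the
graph $G$ has an $(\alpha,\tau,\gamma)$-cover with
\[
\alpha=9m\beta^m\le9m\beta\,2^{\sqrt{2\log\beta\log k}},\qquad
\tau=O\big(4^m(m+n^{1/k})\log n\big).
\]
\end{theorem}

\BfPara{Algorithm} Put $R=4\beta^m\gamma$ and
$\rho_i=2\beta^{m-i}\gamma$, so that $2\rho_i/R=\beta^{-i}$. Define
\[
N_0=n,\qquad N_i=4(4N_{i-1})^{\beta^{-i}},\qquad
\theta_i=\ln(4N_{i-1})/R .
\]
One {\em run}\/ computes labelings $f_0,\dots,f_m:V\to V$, beginning
with $f_0(v)=v$. Every round uses fresh randomness.

\BfPara{Round $i$} If $i=1$, let $\mathcal P_i=\{V\}$. Otherwise, let
$\mathcal P_i$ be a random partition given by weak padding with
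$\Delta=\rho_{i-1}$. For each label $u$, draw an exponential variable
$\xi_u$ of rate $\theta_i$. For $v\in A\in\mathcal P_i$, let $f_i(v)$ be
the winner under the scores
\[
\min(\xi_u,R)-d_A\big(v,\,A\cap f_{i-1}^{-1}(u)\big).
\]

\BfPara{Output} Call $x$ {\em good}\/ if $f_m$ takes at most $N_m$
values on $B(x,2\gamma)$. For each label $u$, the run outputs
\[
C_u=\bigcup_{i=0}^m f_i^{-1}(u)\ \cup
\bigcup_{x\text{ good},\ f_m(x)=u}B(x,\gamma).
\]
The cover consists of the clusters from $\lceil2\cdot4^m\ln n\rceil$
independent runs. For $k\le\log n$, this takes polynomial time given a
sampler for the weak partitions. The analysis is in
Section~\ref{pf:covers}.

\section{From strong covers to strong partitions}\label{sec:partitions}

\begin{theorem}\label{thm:congestion}
Let $D\ge1$ and $0<\epsilon<1$, and let $\mathcal A$ be a partition of
$V$. Suppose that each $A\in\mathcal A$ is contained in a rooted subtree
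$T_A$ of $G$ of depth at most $D$, and that each vertex lies in at most
$\tau$ of these trees. Then there is a random partition of $V$ with
strong diameter
\[
O\!\left(\frac D\epsilon\Big(D+\frac1\epsilon\log\frac{2D\tau}{\epsilon}\Big)\right)
\]
that cuts each edge $e$ lying inside a part of $\mathcal A$ with
probability at most $\epsilon w(e)$.
\end{theorem}

\BfPara{Algorithm} Put $\eta=\epsilon/7$, $L=\lceil1/\eta\rceil$ and
$s=2D+(8/\eta)\ln(24D\tau/\eta^3)$.

\BfPara{Choosing owners} Each vertex independently chooses an {\em
owner}\/ in $\mathcal A$. With probability $1-\eta$ it chooses its own
part. Otherwise it chooses uniformly among the parts whose trees contain
it. Let $W_A$ be the set of vertices owned by $A$. These sets partition
$V$, and $W_A\subseteq V(T_A)$.

\BfPara{Forming groups} Fix $A$. For $z\in V(T_A)$, let $\lev(z)$ be the
number of edges on its root path in $T_A$; thus $\lev(z)\le D$. Let
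$\parent(z)$ be its parent, with the root being its own parent. For
$x\in W\subseteq V(T_A)$, define
\[
\cost_W(x,z)=s\cdot\lev(z)+d_W\big(x,\{v\in W:\parent(v)=z\}\big).
\]
Draw independent exponential variables $\xi_z$ of rate $\eta$. Assign
each $x\in W_A$ to the winner $z$ under the scores
$\min(\xi_z,s/4)-\cost_{W_A}(x,z)$. The vertices of $W_A$ assigned to
$z$, if there are any, form a {\em group}\/ with {\em exit}\/ $z$. The
exit need not belong to $W_A$.

\BfPara{Joining groups} Let each group point to the group containing its
exit. Each weakly connected component of this digraph has one cycle,
possibly a loop. In each component, choose a group $g^*$ uniformly from
the cycle and an offset $j$ uniformly from $\{0,\dots,L-1\}$. The {\em
rank}\/ of a group is the number of arcs on its path to $g^*$. Mark all
groups whose rank is at least $L$ and congruent to $j$ modulo $L$. If
the cycle has more than $L$ groups, mark $g^*$ as well.

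From an unmarked group, follow arcs, stopping at the first group that
either is $g^*$ or points to a marked group. The exit of this last group
is the {\em anchor}\/ of the starting group. Each anchor forms a cluster
together with all groups anchored at it. All remaining vertices become
singletons.

\smallskip
A cover provides the input for this algorithm.

\begin{lemma}\label{lem:pieces}
Let $0<\eta\le1/2$ and $\gamma=(2/\eta)\ln(\tau/\eta)$. Given an
$(\alpha,\tau,\gamma)$-cover, there is a random assignment of each
vertex to a cluster containing it such that the endpoints of each edge
$e$ are assigned differently with probability at most $3\eta w(e)$.
\end{lemma}

\begin{corollary}\label{cor:partition}
Let $G$ be weakly $\beta$-padded with $2\le\beta\le\log n$, and let
$0<\epsilon<1$. Then $G$ has a random partition of strong diameter
$\epsilon^{-4}2^{O(\sqrt{\log\beta\log\log n})}$ that cuts each edge $e$
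with probability at most $\epsilon w(e)$.
\end{corollary}

These three statements are proved in Section~\ref{pf:partitions}.

\section{Lower bounds}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $8\le\beta\le k\le\log n$, with $k$ larger than an absolute
constant. There are an $n$-vertex $\beta$-ultrametric graph $G$ and a
number $\Delta=2^{\Omega(\sqrt{\log\beta\log k})}$ such that
\[
\val_\Delta(G)<\frac1{n^{1/k}\log^2n}.
\]
If $\beta\to\infty$ and $\log\beta=o(\log k)$, then one can take
$\log\Delta\ge(1-o(1))\sqrt{2\log\beta\log k}$.
\end{theorem}

The construction starts from a graph of large girth and degree, which is
hard to decompose in either sense. We take many copies and add shortcuts
that give each copy small weak diameter. So many copies compete for the
same shortcut vertices that strong clusters gain almost nothing from
them. The shortcuts form a new obstruction at a larger scale, which is
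hidden in the same way. The following lemma describes one step.

\begin{lemma}\label{lem:hide}
Let $q\ge2$ and $h\ge1$ be integers, let $\delta>1$, and put
$\Delta=h\delta$. Let $H$ be a graph with $N\ge q$ vertices and at least
one unit edge. There is a graph $H'$, obtained from disjoint copies of
$H$ by adding vertices and edges of length $\delta$, such that:
\begin{enumerate}
\item each copy of $H$ has weak diameter at most $4\delta$ in $H'$;
\item $H'$ has at most $N^{16h}$ vertices;
\item $\val_\Delta(H')\le\val_\Delta(H)+1/q$.
\end{enumerate}
\end{lemma}

Combining the upper and lower bounds gives our main conclusion.

\begin{corollary}\label{cor:tight}
Let $8\le\beta\le k\le\log n$, with $k$ larger than an absolute
constant.
\begin{enumerate}
\item The least $\alpha$ such that every weakly $\beta$-padded
$n$-vertex graph has an $(\alpha,n^{1/k}\log^2n,\gamma)$-cover for every
$\gamma$ is $2^{\Theta(\sqrt{\log\beta\log k})}$. If $\beta\to\infty$
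and $\log\beta=o(\log k)$, it is
$2^{(1+o(1))\sqrt{2\log\beta\log k}}$.
\item Fix $0<\epsilon<1$. The least $\Delta$ such that every such graph
has a random partition of strong diameter at most $\Delta$, cutting each
edge $e$ with probability at most $\epsilon w(e)$, is
$2^{\Theta(\sqrt{\log\beta\log\log n})}$ as $n\to\infty$.
\item There are $8$-ultrametric $n$-vertex graphs in which, for every
distribution over spanning trees, the endpoints of some unit edge have
expected tree distance $2^{\Omega(\sqrt{\log\log n})}$.
\end{enumerate}
\end{corollary}

Section~\ref{pf:lower} contains the proofs.

\section{The cluster aggregation problem}\label{sec:agg}
An instance consists of a graph, a partition into clusters, and a set
$S$ of {\em portals}. A solution assigns each cluster to a portal.
Suppose that the cluster of $v$ is assigned to $p$, and let $Q$ be the
union of all clusters assigned to $p$. The {\em detour}\/ of $v$ is
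$d_Q(v,p)-d(v,S)$, taken to be infinite if $p\notin Q$. If the clusters
have strong diameter at most $D$, then some solution has all detours
$O(D\log n)$~\cite{BCFHHR}. We prove the matching bound in
Section~\ref{pf:agg}.

\begin{theorem}\label{thm:agg}
For every integer $t\ge1$, there is an instance on an outerplanar graph
with $2^{t+1}$ vertices, two portals, and clusters of strong diameter at
most 1, in which every solution gives some vertex a detour of at least
$t/2$.
\end{theorem}

\section{Proofs for Section~\ref{sec:covers}}\label{pf:covers}

\begin{lemma}\label{lem:good}
In one run, each vertex $x$ is good with probability at least $4^{-m}$.
\end{lemma}
\begin{proof}
Let $\mathcal E_i$ be the event that $f_i$ takes at most $N_i$ values on
$B(x,\rho_i)$. The event $\mathcal E_0$ always holds, and
$\mathcal E_m$ says that $x$ is good. Fix an outcome of the first $i-1$
rounds in $\mathcal E_{i-1}$. It suffices to show that $\mathcal E_i$
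then has probability at least $1/4$.

Let $A$ be the cluster of $\mathcal P_i$ containing $x$. With
probability at least $1/2$ we have $B(x,\rho_i)\subseteq A$; fix such a
partition. The labeling $f_{i-1}$ takes at most $N_{i-1}$ values on $A$.
This is immediate for $i=1$, and for $i>1$ it follows from
$A\subseteq B(x,\rho_{i-1})$. Only these labels can have finite score at
$x$. The probability that one of them has $\xi_u>R$ is at most
$N_{i-1}e^{-\theta_iR}=1/4$.

A shortest path from $x$ to any $y\in B(x,\rho_i)$ stays in this ball,
so $d_A(x,y)\le\rho_i$. Each finite score therefore changes by at most
$\rho_i$ between $x$ and $y$. Hence the score of $f_i(y)$ at $x$ is
within $2\rho_i$ of the largest score at $x$. Let $Z$ be the number of
labels within $2\rho_i$ of the largest score at $x$ when the shifts are
not capped at $R$. Lemma~\ref{lem:shift} gives
\[
\E Z\le e^{2\theta_i\rho_i}=(4N_{i-1})^{\beta^{-i}}=N_i/4,
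\]
so $\Pr[Z>N_i]\le1/4$. Thus, with probability at least $1/2$, no
relevant shift is capped and $Z\le N_i$. In that case $\mathcal E_i$
holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
{\em Strong diameter.} In round $i$, the old label of a vertex $v$ has
nonnegative score at $v$. So if $f_i(v)=u$ and $v\in A\in\mathcal P_i$,
then $d_A(v,A\cap f_{i-1}^{-1}(u))\le R$. By Lemma~\ref{lem:path}, there
is a path of length at most $R$ inside $f_i^{-1}(u)$ from $v$ to a
vertex of $f_{i-1}^{-1}(u)$. Since $f_0^{-1}(u)=\{u\}$, every vertex of
$C_u$ is within $mR+\gamma$ of $u$ in $G[C_u]$. The strong diameter is
at most $(8m\beta^m+2)\gamma\le9m\beta^m\gamma$.

{\em Overlap.} The numbers $h_i=\ln(4N_i)$ satisfy
$h_i=\ln16+\beta^{-i}h_{i-1}$. As $\beta\ge2$ and
$\beta^{m(m+1)/2}\ge k$, we get
\[
h_m\le\frac{\ln(4n)}k+2\ln16,\qquad\text{and so}\qquad
N_m\le128\,n^{1/k}.
\]
A vertex $v$ belongs to at most $m+1$ clusters through its own labels.
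It also belongs to $C_{f_m(x)}$ for each good $x\in B(v,\gamma)$. If
there is such an $x$, all the others lie in $B(x,2\gamma)$, so together
they have at most $N_m$ labels. One run thus has overlap at most
$m+1+N_m$.

{\em Covering.} A run covers $B(x,\gamma)$ whenever $x$ is good. By
Lemma~\ref{lem:good}, the probability that some vertex is good in none
of the runs is at most $n\cdot e^{-2\ln n}=1/n$.
\end{proof}

\section{Proofs for Section~\ref{sec:partitions}}\label{pf:partitions}

\begin{lemma}\label{lem:diam}
The algorithm outputs a partition of strong diameter at most $8LsD$.
Given the groups, each group is marked with probability at most $2\eta$.
\end{lemma}
\begin{proof}
Let $x\in W_A$ have exit $z$. Since
$\cost_{W_A}(x,\parent(x))\le sD$, we have
$\cost_{W_A}(x,z)\le sD+s/4$. By Lemma~\ref{lem:path}, a path of at most
this length runs inside the group of $x$ to a vertex whose parent is
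$z$. At most one more edge, of length at most $D\le s/2$, reaches $z$.
So $x$ reaches its exit within distance $2sD$, using only its group and
the exit.

An anchor is either a vertex of a marked group or the exit of an
unmarked $g^*$. In the second case the cycle has at most $L$ groups.
They all have rank less than $L$, so they are unmarked and share this
anchor, which lies in one of them. In neither case does an anchor lie in
a group anchored elsewhere. Hence the clusters are disjoint.

The walk that defines the anchor of a group visits at most $2L$ groups.
All of them are unmarked and have the same anchor. Passing from exit to
exit, each vertex therefore reaches its anchor within distance
$2L\cdot2sD$ inside its cluster.

Finally, a given group is marked through the offset with probability at
most $1/L$, and it is chosen as a marked $g^*$ with probability at most
$1/L$.
\end{proof}

Fix $A\in\mathcal A$ and $x\in A$. For $x\in W\subseteq V(T_A)$, put
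$\mu(W)=\min_z\cost_W(x,z)$; recall that $\mu(W)\le sD$. When
$x\in W_A$, call $z$ a {\em contender}\/ if
$\cost_{W_A}(x,z)<\mu(W_A)+s/2$. The next lemma removes the dependence
on $n$.

\begin{lemma}\label{lem:contenders}
Conditioned on $x\in W_A$, the expected number of contenders is at most
$3sD\tau/\eta$.
\end{lemma}
\begin{proof}
Write $W=W_A$. Each $z\in V(T_A)\setminus\{x\}$ belongs to $W$
independently, with probability at least $p=\eta/\tau$. Call such a
vertex {\em pivotal}\/ if
\[
\mu(W\cup\{z\})<\mu(W\setminus\{z\}).
\]
This event is independent of whether $z\in W$.

Let $z$ be a contender other than the root. Its cost is attained by a
path in $G[W]$ from $x$ to a child of $z$. In $G[W\cup\{z\}]$ this path
extends to $z$ by an edge of length at most $D\le s/2$. Therefore
\[
\mu(W\cup\{z\})\le\cost_{W\cup\{z\}}(x,\parent(z))
\le\cost_W(x,z)-s+D<\mu(W).
\]
It follows that $z\notin W$, so $z\ne x$, and that $z$ is pivotal.

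On the other hand, fix a path attaining $\mu(W)$. Every pivotal vertex
that belongs to $W$ lies on this path, since deleting any other vertex
leaves $\mu$ unchanged. The path has length at most $sD$, so it has at
most $sD+1$ vertices. Hence
\[
p\sum_z\Pr[z\text{ is pivotal}]
\le\sum_z\Pr[z\text{ is pivotal and }z\in W]\le sD+1.
\]
Counting the root as well, the expected number of contenders is at most
$1+(sD+1)/p\le3sD/p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:congestion}]
Lemma~\ref{lem:diam} gives the diameter bound. Let $xy$ be an edge of
length $w$ inside a part $A$. If $w\ge s/8$, then $\eta w\ge1$ and there
is nothing to prove. Assume $w<s/8$. The edge is uncut unless one of the
following events occurs.
\begin{enumerate}
\item One of $x,y$ is outside $W_A$. This has probability at most
$2\eta$.

\item We have $x\in W_A$, and $\xi_z>s/4$ for some contender $z$. By
Lemma~\ref{lem:contenders}, the inequality $se^{-\eta s/8}\le8/\eta$,
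and the choice of $s$, this has probability at most
\[
\frac{3sD\tau}\eta\,e^{-\eta s/4}
\le\frac{24D\tau}{\eta^2}\,e^{-\eta s/8}\le\eta.
\]

\item Neither of the first two events occurs, but $x$ and $y$ have
different exits. Finite costs at $x$ and $y$ differ by at most $w$. So
both exits have cost at most $\mu(W_A)+s/4+2w$ at $x$, and both are
contenders. Their shifts are not capped, and their scores at $x$ are
within $2w$ of the largest. The set of contenders depends only on the
owners. Applying Lemma~\ref{lem:shift} to this set bounds the
probability by $2\eta w$.

\item The group of $x$ is marked. This has probability at most $2\eta$.
\end{enumerate}
As $w\ge1$, the total is at most $7\eta w=\epsilon w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pieces}]
For each cluster $C$, the function
$\phi_C(v)=\min(\gamma,d(v,V\setminus C))$ is 1-Lipschitz and vanishes
outside $C$. By the covering property, $\max_C\phi_C(v)=\gamma$ for
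every $v$. Draw independent exponential variables $\xi_C$ of rate
$\eta$, and assign $v$ to a cluster maximizing
$\phi_C(v)+\min(\xi_C,\gamma/2)$. That cluster has
$\phi_C(v)\ge\gamma/2$, so it contains $v$.

Let $xy$ have length $w$. If $w\ge\gamma/2$, then $3\eta w\ge1$.
Otherwise, the clusters chosen by $x$ and $y$ both contain $x$, and
their scores at $x$ differ by at most $2w$. At most $\tau$ clusters
contain $x$. One of them has a capped shift with probability at most
$\tau e^{-\eta\gamma/2}=\eta$. By Lemma~\ref{lem:shift}, the two choices
differ with probability at most $\eta+2\eta w\le3\eta w$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:partition}]
Theorem~\ref{thm:cover} with $k=\log n$ gives covers of every radius
with $\alpha=2^{O(\sqrt{\log\beta\log\log n})}$ and $\tau=O(\log^2n)$.
Apply Lemma~\ref{lem:pieces} with $\eta=\epsilon/6$. The vertices
assigned to a cluster $C$ form a part, and its tree is a shortest-path
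tree of $G[C]$. These trees have depth at most $D=\alpha\gamma$, and
each vertex is in at most $\tau$ of them. Now apply
Theorem~\ref{thm:congestion} with parameter $\epsilon/2$. An edge $e$ is
cut with probability at most $\epsilon w(e)$ in total. Since
$\epsilon^{-1}\log(2D\tau/\epsilon)=O(D)$, the strong diameter is
$O(D^2/\epsilon)=O(\alpha^2\epsilon^{-3}\log^2(\tau/\epsilon))$, which
is within the stated bound.
\end{proof}

\section{Proofs for Section~\ref{sec:lower}}\label{pf:lower}
We use the theorem of Erd\H{o}s and Sachs~\cite{ES}: for integers
$r,g\ge3$, there is an $r$-regular graph of girth at least $g$ with at
most $r^g$ vertices. In an unweighted graph of girth at least $2j+2$,
every ball of radius $j$ induces a tree. The intermediate graphs below
need not be connected.

\begin{proof}[Proof of Lemma~\ref{lem:hide}]
Take the bipartite double cover of an $Nq$-regular graph of girth at
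least $2h+4$, and split each vertex on one side into $q$ vertices of
degree $N$. Neither operation decreases the girth. We obtain a bipartite
graph $\Gamma$ with sides $I$ and $U$, in which each $a\in I$ has degree
$N$ and
\[
|I|=q|U|,\qquad |U|\le(Nq)^{2h+4}.
\]
The graph $H'$ consists of the vertices of $U$ and, for each $a\in I$, a
copy $H_a$ of $H$ and a new vertex $c_a$. Join the vertices of $H_a$ to
the $N$ neighbours of $a$ by a perfect matching, and join $c_a$ to all
these neighbours. Give each new edge length $\delta$.

Every vertex of $H_a$ is within $2\delta$ of $c_a$, which proves the
first property. The second follows from
$|U|(1+q(N+1))\le(Nq)^{2h+6}\le N^{16h}$.

For the third, fix a $\Delta$-packing $y$ of $H'$. Say that a cluster
{\em repeats}\/ at $a\in I$ if it contains at least two neighbours of
$a$ in $U$. We claim that a cluster $C$ of strong diameter at most
$\Delta$ repeats at no more than $|C\cap U|$ vertices.

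To see this, map $H'$ to $\Gamma$ by sending $H_a$ and $c_a$ to $a$. A
path of length at most $\Delta$ uses at most $h$ new edges, so the image
of $C$ lies in a ball of radius $h$. The set $J$ of vertices at which
$C$ repeats lies in the concentric ball of radius $h+1$, which induces a
tree. Thus $J\cup(C\cap U)$ induces a forest with at least $2|J|$ edges.
This gives $2|J|\le|J|+|C\cap U|$, as claimed.

Summing over clusters,
\[
\sum_{a\in I}\ \sum_{C\text{ repeats at }a}y_C
\le\sum_Cy_C|C\cap U|\le|U|=|I|/q .
\]
Choose $a$ such that the clusters repeating at $a$ have total weight at
most $1/q$.

A simple path that leaves $H_a$ and returns to it passes through two
different neighbours of $a$, because the edges leaving $H_a$ form a
matching. So if $C$ does not repeat at $a$, its intersection with $H_a$
has strong diameter at most $\Delta$ in $H_a$. These intersections, with
their weights added when they coincide, form a $\Delta$-packing of
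$H_a$. It gives weight at most $\val_\Delta(H)$ to some unit edge. The
repeating clusters add at most $1/q$ to the weight of that edge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
{\em Parameters.} Let
$\lambda=\lfloor\min(\beta,\sqrt k)/4\rfloor\ge2$. Let $m$ be the
largest integer for which
\[
\kappa:=16^{m+1}\lambda^{m(m+1)/2}\le\frac k{8\log k}.
\]
For large $k$ we have $m\ge1$. Put $\Delta=\lambda^m$ and
$q=\lfloor n^{1/\kappa}\rfloor\ge2$.

Write $b=\log\lambda\ge1$. The maximality of $m$ gives
\[
\frac{b(m+9)^2}2\ge4(m+2)+\frac{b(m+1)(m+2)}2>\log\frac k{8\log k}.
\]
Hence $(m+9)b\ge(1-o(1))\sqrt{2b\log k}$ as $k\to\infty$. Since
$m\ge(m+9)/10$ and $b=\Omega(\log\beta)$, we get
$\log\Delta=mb=\Omega(\sqrt{\log\beta\log k})$. If $\beta\to\infty$ and
$\log\beta=o(\log k)$, then $b=(1-o(1))\log\beta$ and
$9b=o(\sqrt{b\log k})$. This gives the sharper estimate.

{\em Construction.} Let $H_0$ be a $2q$-regular graph with unit edges,
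girth at least $2\Delta+2$, and at most
$(2q)^{2\Delta+2}\le q^{8\Delta}$ vertices. For $i=1,\dots,m$, obtain
$H_i$ from $H_{i-1}$ by Lemma~\ref{lem:hide} with $\delta=\lambda^i$ and
$h=\lambda^{m-i}$. Then
\[
\log_q|V(H_m)|\le8\lambda^m\prod_{i=1}^m16\lambda^{m-i}=\kappa/2,
\]
so $H_m$ has at most $\sqrt n$ vertices. Add isolated vertices until
there are $n-1$. Form $G$ by joining one further vertex to all the
others by edges of length $\lambda^{m+1}$.

{\em The metric.} For $x\ne y$, let $u(x,y)$ be the minimum, over paths
from $x$ to $y$, of the largest edge length on the path. This defines an
ultrametric with $u\le d$. Suppose that $u(x,y)=\lambda^i$. If $i<m$,
then $x$ and $y$ lie in the same copy of $H_i$, so
$d(x,y)\le4\lambda^{i+1}$. If $i\ge m$, then
$d(x,y)\le2\lambda^{m+1}$. In both cases
$d(x,y)\le4\lambda\,u(x,y)\le\beta\,u(x,y)$.

{\em The value.} In $H_0$, a cluster $C$ of strong diameter at most
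$\Delta$ induces a tree, so it contains fewer than $|C|$ edges. Any
$\Delta$-packing of $H_0$ therefore satisfies
\[
\sum_e\sum_{C\supseteq e}y_C\le\sum_Cy_C|C|\le|V(H_0)|=|E(H_0)|/q .
\]
Thus $\val_\Delta(H_0)\le1/q$. The last vertex of $G$ is farther than
$\Delta$ from all the others, so it belongs to no cluster containing a
unit edge. Lemma~\ref{lem:hide} now gives
$\val_\Delta(G)\le(m+1)/q$.

Finally, put $\ell=(\log n)/k\ge1$. We have $m+1\le k$ and
$\log\log n=\log\ell+\log k\le2\ell\log k$. Consequently
\[
\log\big((m+1)\,n^{1/k}\log^2n\big)\le6\ell\log k<8\ell\log k-1\le\log q,
\]
which is the required bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The upper bounds are Theorem~\ref{thm:cover} and
Corollary~\ref{cor:partition}. Note that the overlap in
Theorem~\ref{thm:cover} is $2^{O(\sqrt{\log k})}n^{1/k}\log n$, which is
at most $n^{1/k}\log^2n$ for large $k\le\log n$. For the lower bounds,
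take $G$ and $\Delta$ from Theorem~\ref{thm:lower}.

(1) Give weight $1/\tau$ to each cluster of a $(\Delta,\tau,1)$-cover.
This is a $\Delta$-packing of value at least $1/\tau$, so
$\tau>n^{1/k}\log^2n$.

(2) Take $k=\log n$. For a random partition of strong diameter at most
$\Delta$, let $y_C$ be the probability that $C$ is one of its clusters.
This is a $\Delta$-packing, so some unit edge is cut with probability
greater than $1-1/\log^2n$.

(3) Take $k=\log n$ and $\beta=8$. Root a random spanning tree $T$, and
divide the real line into intervals of length $\Delta/2$ with a uniform
random offset. Delete each tree edge whose endpoints have root distances
in different intervals. The remaining components have strong diameter at
most $\Delta$. Vertices $x$ and $y$ are separated with probability at
most $2\,\E[d_T(x,y)]/\Delta$, where $d_T$ is distance in $T$. By the
argument for (2), this probability is at least $1/2$ for some unit edge
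$xy$. So $\E[d_T(x,y)]\ge\Delta/4$.
\end{proof}

\section{Proofs for Section~\ref{sec:agg}}\label{pf:agg}

\begin{proof}[Proof of Theorem~\ref{thm:agg}]
Begin with portals $a$ and $b$, each a singleton cluster of {\em
height}\/ 0. We associate an ordered pair of vertices with each binary
string of length at most $t$. The empty string has the pair $(a,b)$.

Suppose that a string $\sigma$ of length less than $t$ has the pair
$(x,y)$. Create vertices $x'$ and $y'$ of height $(|\sigma|+1)t$. Join
them by a {\em horizontal}\/ edge of length 1, and make $\{x',y'\}$ a
cluster. Add edges $xx'$ and $yy'$, each of length equal to the
difference between the heights of its endpoints. Give $\sigma0$ the pair
$(y',y)$ and $\sigma1$ the pair $(x,x')$.

The graph has $2+2(2^t-1)=2^{t+1}$ vertices. The first step creates a
path. Each later step attaches a new path across an outer edge that has
not been used for this purpose, so the graph is outerplanar. The
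distance from a vertex to $S=\{a,b\}$ is its height. The length of a
path from $v$ to a portal is the height of $v$, plus twice the total
ascent, plus the number of horizontal edges.

Suppose that a solution has all detours less than $t/2$. An ascending
edge adds at least $2t$ to the detour, so the shortest paths that
realize the detours never ascend. Every edge leaving a portal ascends.
Thus $a$ is assigned to $a$, and $b$ to $b$.

We show by induction on $j\le t$ that some string of length $j$ has a
pair $(x,y)$ in which $x$ is assigned to $a$, $y$ is assigned to $b$,
and the two detours sum to $j$. This holds for $j=0$. Suppose that it
holds for $\sigma$, with $|\sigma|=j<t$.

If the cluster $\{x',y'\}$ is assigned to $a$, then the path from $y'$
to $a$ can neither ascend nor enter $y$. It must begin $y',x',x$. The
detour of $y'$ is therefore one more than that of $x$, and $\sigma0$ has
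the required property. If the cluster is assigned to $b$, the symmetric
argument applies to $\sigma1$.

For $j=t$, one of the two detours is at least $t/2$, a contradiction.
\end{proof}

\section{Conclusions}
Weak padding with constant parameter guarantees strong covers of
near-logarithmic overlap and stretch $2^{O(\sqrt{\log\log n})}$. It also
guarantees partitions of that strong diameter which cut each edge with
probability at most a small constant times its length. Neither bound can
be improved beyond the constant in the exponent, even for graphs that
are close to ultrametrics. We have also shown that the logarithmic bound
for cluster aggregation is optimal.

Several questions remain open. The cover theorem has the same loss at
every scale, but the partition theorem is shown to be tight only for
fixed $\epsilon$. Can the factor $\epsilon^{-4}$ in
Corollary~\ref{cor:partition} be replaced by $\epsilon^{-1}$? This would
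remove the role of the minimum edge length. Is the lower bound for
spanning trees in Corollary~\ref{cor:tight} tight? Finally, our hard
graphs contain subgraphs that are not weakly padded with small
parameter. Does strong diameter cost only a constant factor when every
subgraph is weakly $O(1)$-padded?

\end{document}
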